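# A reduction of the Erdős–Rothschild problem to codes for all but finitely many parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1974, Erdős and Rothschild asked for the largest number $F(n)$ of $s$-edge colourings without a monochromatic $K_k$ that an $n$-vertex graph can have. The answer is known for $s\le 3$. For $s\ge4$, even the growth rate has been published for only five pairs $(k,s)$.

We prove that, for all but finitely many pairs with $s\ge4$, almost every such colouring of an extremal graph has all of its colour classes $(k-1)$-partite. This expresses $F(n)$, up to a factor $1+o(1)$, as the maximum of an explicit partition function. It also identifies the growth rate as the largest expected logarithm of the Hamming distance between two independent, identically distributed words in $[k-1]^s$. As $k,s\to\infty$ at any relative speed, this maximum exceeds its value at the uniform distribution by $k^{-(\tau+o(1))s}$, where $\tau=0.4296\ldots$ is explicit.

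## 1. Introduction

Let $k\ge3$ and $s\ge2$ be integers. A colouring $\chi:E(G)\to[s]$ of a graph $G$ is *valid* if it has no monochromatic $K_k$. Write $F(G)$ for the number of valid colourings of $G$. The Erdős–Rothschild problem [10] is to determine
$$F(n):=\max_{|V(G)|=n}F(G)$$
and the *extremal* graphs, which attain this maximum. Throughout, we put
$$q:=k-1,\qquad p:=1-1/q.$$
The Turán graph $T_q(n)$ shows that $F(n)\ge s^{t_q(n)}$, where $t_q(n)$ is its number of edges. The *growth rate*
$$Q=Q(k,s):=\lim_{n\to\infty}\frac{\log F(n)}{n^2/2}$$
exists by a result of Alon, Balogh, Keevash and Sudakov [1].

### 1.1. Known cases

Yuster [19] showed that the Turán bound is tight for $(k,s)=(3,2)$. In [1] this was extended to $s\in\{2,3\}$ and every $k$, and the bound was shown to fail by an exponential factor whenever $s\ge4$. The same paper proves that $e^Q=(1+o(1))ps$ as $k+s\to\infty$. Table 1 lists the solved cases that we know of.

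| $(k,s)$ | Extremal graph, $n$ large | Reference |
|---|---|---|
| $(k,2)$, $(k,3)$ | $T_{k-1}(n)$ | [1, 19] |
| $(3,4)$ | $T_4(n)$ | [1, 18] |
| $(3,5)$ | growth rate only | [7] |
| $(3,6)$, $(3,7)$ | $T_8(n)$ | [7, 16] |
| $(4,4)$ | $T_9(n)$ | [1, 18] |

*Table 1. Previously solved cases.*

Pikhurko, Staden and Yilma [17] showed that $Q$ is the value of an optimisation problem over $s$-tuples of $K_k$-free graphs, whose order is bounded by a Ramsey number. Pikhurko and Staden [15, 16] proved stability and exact results under an *extension property*, which one checks after solving that problem. Gupta, Pehova, Powierski and Staden [11] carried this framework over to other forbidden patterns and resolved the dichromatic triangle case. For monochromatic cliques they note that no general conjecture is available, and that the colour classes of optimal solutions are expected typically to be Turán graphs [11, Sections 1.1 and 8.4].

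### 1.2. Colourings from codes

For words $u,v\in[q]^s$, let $\Delta(u,v)$ be the set of coordinates in which they differ, and let $d(u,v):=|\Delta(u,v)|$. We use the convention $\log0:=0$.

**Construction 1.1.** Choose a labelling $z:V(G)\to[q]^s$, and give each edge $xy$ any colour in $\Delta(z(x),z(y))$. The $c$-th coordinate $z_c$ is then a proper $q$-colouring of the edges of colour $c$, viewed as a graph on $V(G)$. So the colouring is valid.

Instances of this construction occur in [1] and, through Hadamard matrices, in [16]. The number of pairs $(z,\chi)$ that it produces is
$$Z(G):=\sum_{z:V(G)\to[q]^s}\ \prod_{xy\in E(G)}d(z(x),z(y)).$$
Let $Z(n)$ be the maximum of $Z(G)$ over $n$-vertex graphs. The *energy* of a probability distribution $\mu$ on $[q]^s$ is
$$\mathcal E(\mu):=\sum_{u,v\in[q]^s}\mu(u)\mu(v)\log d(u,v).$$
If we distribute the labels according to $\mu$ and join all vertices with distinct labels, we obtain $Q\ge\mathcal E(\mu)$.

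## 2. Main results

We fix a sufficiently large absolute constant $C$, and call $(k,s)$ *large* if $k\ge3$, $s\ge4$ and $k+s\ge C$. Only finitely many pairs are neither large nor among the cases $s\le3$ solved in [1].

### 2.1. The number of colourings

Our main theorem says that Construction 1.1 accounts for almost all valid colourings.

**Theorem 2.1.** *For every large pair $(k,s)$ there is $\gamma>0$ such that the following hold for all sufficiently large $n$ and every $n$-vertex graph $G$.*

*(i) At most $e^{-\gamma n}F(n)$ valid colourings of $G$ have a colour class that is not $q$-partite.*

*(ii) $\big|F(G)-(q!)^{-s}Z(G)\big|\le e^{-\gamma n}F(n)$.*

*In particular, $F(n)=(1+O(e^{-\gamma n}))\,(q!)^{-s}Z(n)$.*

Part (i) is an analogue of the theorem of Kolaitis, Prömel and Rothschild [13] that almost all $K_k$-free graphs are $q$-partite. No extension property is assumed.

### 2.2. The growth rate

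Basic optimal solutions are defined in Section 3, as in [11].

**Theorem 2.2.** *If $(k,s)$ is large, then*
$$Q(k,s)=\max_\mu\mathcal E(\mu).$$
*The basic optimal solutions are exactly those given by maximisers $\mu$ whose support is a code of minimum distance at least two. In particular, all of their colour classes are complete $q$-partite.*

The uniform distribution has energy
$$Q_{\rm bin}:=\sum_{j=1}^s\binom sjp^j(1-p)^{s-j}\log j .$$
Let $\gamma_{\rm E}$ be Euler's constant, and let $\tau:=1-\exp(-e^{-\gamma_{\rm E}})=0.4296\ldots$.

**Theorem 2.3.** *For every $\varepsilon>0$ there is $s_1$ such that, for all $s\ge s_1$ and all $k\ge3$,*
$$2^{-s}q^{-(\tau+\varepsilon)s}\le Q(k,s)-Q_{\rm bin}\le q^{-(\tau-\varepsilon)s}.$$
*Moreover, for large $n$, every extremal graph has clique number at least $q^{(\tau-\varepsilon)s}$ and chromatic number at most $q^s$.*

Pikhurko and Staden [16] asked whether $T_{s+1}(n)$ is the extremal graph for $k=3$ and $s\equiv3\pmod4$ with $s\ge7$. By Theorem 2.3, the answer is negative for all large $s$.

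We do not settle the finitely many remaining pairs, and we do not find the maximisers of $\mathcal E$ explicitly.

### 2.3. Methods

If all colours but one are fixed, the optimisation problem asks for a $K_k$-free graph of maximum weight. We show that this graph is $q$-partite under a weak condition on the weights, with constants independent of $q$. Related minimum degree results were proved by Balogh, Keevash and Sudakov [6] and by Alon, Shapira and Sudakov [2]. Our proof examines the non-neighbourhoods of a clique, in the spirit of Andrásfai, Erdős and Sós [4].

To verify the condition, we compare each vertex with a random hybrid which copies different vertices in different colours. We do this for the maximiser of a penalised objective, as in Ekeland's variational principle [9]. The result is a stability theorem with a linear error bound. This linearity replaces the extension property in a vertex-deletion count of the kind used in [1, 13].

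### 2.4. Organisation and notation

Section 3 states the stability theorem and deduces Theorem 2.2. Section 4 contains the weighted Turán theorem, and Section 5 proves stability. Theorems 2.1 and 2.3 are proved in Sections 6 and 7. Section 8 lists open problems, and one elementary lemma is proved in the Appendix.

Logarithms are natural, $x_+:=\max\{x,0\}$, and $\eta:=10^{-3}$. The symbols $\mathbb E_x$ and $\mathbb P_x$ refer to a uniformly random vertex $x$. We write $\alpha\ll\beta$ if $\alpha$ is sufficiently small in terms of $\beta$.

## 3. An optimisation problem

A *template* on a finite set $V$ is a map $\phi:\binom V2\to2^{[s]}$ such that each graph $\phi^{-1}(c):=\{xy:c\in\phi(xy)\}$ is $K_k$-free. Put $\phi(xx):=\emptyset$ and $\phi_{xy}:=|\phi(xy)|$.

> **Problem $Q$.** Maximise $\sum_{i,j\in[r]}\alpha_i\alpha_j\log\phi_{ij}$ over all $r\in\mathbb N$, all templates $\phi$ on $[r]$ and all probability vectors $\alpha$.

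By [17] (see also [11, Sections 3 and 4]), the maximum equals $Q$. It is attained by a *basic* solution, meaning one with all $\alpha_i>0$ and $\phi_{ij}\ge2$ for all $i\ne j$. A distribution $\mu$ on $[q]^s$ gives a feasible solution of value $\mathcal E(\mu)$: take its support as the vertex set, $\phi=\Delta$ and $\alpha=\mu$.

We mostly use uniform weights. For templates $\phi,\psi$ on $V$, let
$$\operatorname{val}(\phi):=\mathbb E_{x,y}\log\phi_{xy}\le Q,\qquad \operatorname{dist}(\phi,\psi):=\mathbb P_{x,y}\big(\phi(xy)\ne\psi(xy)\big).$$

**Theorem 3.1 (Stability).** *For every large pair $(k,s)$ there are $\theta>0$ and $N_0$ with the following property. For each template $\phi$ on a set $V$ of size $N\ge N_0$, there are a template $\psi$ on $V$ and a labelling $z:V\to[q]^s$ such that:*

*(S1) $\theta\operatorname{dist}(\phi,\psi)\le Q-\operatorname{val}(\phi)$.*

*(S2) $\psi(xy)\subseteq\Delta(z(x),z(y))$ for all $x,y$, with equality if $d(z(x),z(y))\ge2$.*

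*(S3) For all $c\in[s]$ and $j\in[q]$, at least $(1-2\eta)N/q$ vertices $x$ have $z_c(x)=j$.*

*(S4) For each $x$, at most $\eta N/q$ vertices $y$ have $d(z(x),z(y))\le1$.*

*Proof of Theorem 2.2.* Let $(r,\phi,\alpha)$ be a basic optimal solution. Blow it up to a template on $N$ vertices, with parts of sizes $\alpha_iN+O(1)$. Its value tends to $Q$, so the template $\psi$ of Theorem 3.1 differs from it on $o(N^2)$ pairs.

For large $N$ we can therefore choose a vertex $x_i$ in each part so that $\psi(x_ix_j)=\phi(ij)$ for all $i\neq j$. As $\phi_{ij}\ge2$, (S2) gives $\phi(ij)=\Delta(z(x_i),z(x_j))$. So the solution comes from the distribution $\mu$ with $\mu(z(x_i))=\alpha_i$, and $Q=\mathcal E(\mu)$. Conversely, every maximiser supported on a code of minimum distance at least two gives a basic solution of value $Q$. ∎

## 4. A weighted Turán theorem

**Theorem 4.1.** *Let $q\ge2$ and $|V|=N$. Let $w:V^2\to[0,\infty)$ be symmetric, with $w(x,x)=0$, and suppose that every $x\in V$ satisfies*
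$$\mathbb E_y\big(w(x,y)-1\big)_+\le\eta,\qquad \mathbb E_y\big(1-w(x,y)\big)_+\le\eta/q. \tag{4.1}$$
*Let $G$ be a $K_{q+1}$-free graph on $V$ of maximum total weight. Then $G$ is $q$-partite. Moreover, if $G-X$ is $K_q$-free, then $|X|\ge(1-2\eta)N/q$.*

We use Haxell's theorem [12]: if a graph of maximum degree at most $D$ is partitioned into non-empty classes of size at least $2D$, then some independent set meets every class.

*Proof.* Define the *size* of $X\subseteq V$ to be $\|X\|:=q|X|/N$. Let $\overline N(x)$ be the set of non-neighbours of $x$, including $x$ itself, and put $h(x):=\|\overline N(x)\|$. For a function $f$ on $V^2$, write $\langle f\rangle:=q^2\,\mathbb E_{x,y}f$. The graph $G$ minimises the *cost* $\langle w\mathbf 1_{\text{non-edges}}\rangle$.

**Step 1: degrees.** Turán's theorem gives $\mathbb E_x h(x)\ge1$. By (4.1), the cost of $G$ is at least $q(\mathbb E_xh(x)-\eta)$. A uniformly random $q$-partition has expected cost at most $q(1+\eta)$. Hence $\mathbb E_xh(x)\le1+2\eta$.

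Suppose that $G-X$ is $K_q$-free. Then we may replace the neighbourhood of any vertex $x$ by $V\setminus(X\cup\{x\})$. By optimality,
$$h(x)-\eta\le q\,\mathbb E_yw(x,y)\mathbf 1_{\overline N(x)}(y)\le q\,\mathbb E_yw(x,y)\mathbf 1_X(y). \tag{4.2}$$
Averaging over $x$ gives $1-\eta\le(1+\eta)\|X\|$, which proves the last assertion of the theorem.

We may take $X=\overline N(x')$ for any vertex $x'$. Averaging (4.2) over $x'$ gives
$$h(x)-\eta\le\mathbb E_yw(x,y)h(y)\le1+2\eta+\eta\max h.$$
Altogether,
$$1-2\eta\le h(x)\le1+5\eta\qquad\text{for all }x. \tag{4.3}$$

**Step 2: a partial partition.** A *block* is an independent set of size at least $0.9$. By (4.3), the non-neighbours of a vertex of a block that lie outside that block have size at most $0.11$. Haxell's theorem, applied to the non-edges between blocks, gives the following.

$(\ast)$ *Given subsets of size at least $0.22$ of pairwise disjoint blocks, some clique of $G$ meets each of these subsets.*

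A *frame* consists of disjoint blocks $B_1,\dots,B_t$ and a clique $I$ that is completely joined to $B:=\bigcup_jB_j$. Let $\omega\le q$ be the clique number of $G$. A maximum clique gives a frame with $t=0$ and $t+|I|=\omega$. Among the frames with $t+|I|=\omega$, choose one with $t$ as large as possible. Put $R:=\bigcup_{v\in I}\overline N(v)$, which is disjoint from $B$.

**Claim 4.2.** *The set $V\setminus R$ has a partition into independent sets $W_1,\dots,W_t$.*

*Proof of claim.* A vertex $x\notin R$ is joined to all of $I$. It has $\|B_j\setminus\overline N(x)\|<0.22$ for some $j$, as otherwise $(\ast)$ gives a clique of order $\omega+1$. Put $x$ into $W_j$ for one such $j$. Then $\|\overline N(x)\setminus B_j\|\le1+5\eta-0.68<0.33$.

Suppose that $x,y\in W_j$ are adjacent. Their common neighbourhood in each $B_i$ with $i\ne j$ has size at least $0.24$. By $(\ast)$, there is a clique of order $(t-1)+|I|+2=\omega+1$, a contradiction. ∎

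If $I=\emptyset$, we are done. So suppose that $m:=|I|\ge1$. For $v\in I$, let
$$P_v:=\big\{x:\ \overline N(x)\cap I=\{v\},\ \|\overline N(x)\cap B\|\le1/3\big\}.$$

**Claim 4.3.** *$\|P_v\|<0.9$ for every $v\in I$.*

*Proof of claim.* Two adjacent vertices of $P_v$ would have a common neighbourhood of size at least $0.9-2/3>0.22$ in every $B_i$. Together with $I\setminus\{v\}$ and $(\ast)$, they would give a clique of order $\omega+1$. So $P_v$ is independent. It is also disjoint from $B$ and completely joined to $I\setminus\{v\}$. If it were a block, then adding it to the frame and removing $v$ from $I$ would increase $t$. ∎

Let $R_2$ be the set of vertices $x$ with $|\overline N(x)\cap I|\ge2$, and let $R_3:=R\setminus(R_2\cup\bigcup_vP_v)$. Write $r,r_2,r_3$ for the sizes of $R,R_2,R_3$. Claim 4.3 and (4.3) give
$$r\le0.9m+r_2+r_3,\qquad r+r_2\le(1+5\eta)m .$$
Adding these gives $r/m\le0.95+2.5\eta+r_3/(2m)$. Average this with $r/m\le1+5\eta$ and multiply by $r$ to obtain
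$$r^2/m\le(0.975+4\eta)r+r_3/3. \tag{4.4}$$

**Step 3: a cheaper graph.** Let $\mathcal W:=\bigcup_jW_j\times W_j$. Every vertex of $R_3$ has a set of non-neighbours of size more than $1/3$ outside $R$. Count separately the ordered non-edges in $\mathcal W$, in $R\times V$ and in $(V\setminus R)\times R_3$. By (4.3) and (4.1), the cost of $G$ is at least
$$\langle w\mathbf 1_{\mathcal W}\rangle+(1-2\eta)r+r_3/3-2\eta r. \tag{4.5}$$

Put $\rho:=|R|/N=r/q$ and $\kappa_j:=|W_j|/N\le(1+5\eta)/q$. We form a random partition into $t$ old classes and $m$ new classes, treating the vertices independently:

- Every vertex goes to each new class with probability $\rho/m$.
- A vertex of $W_j$ goes to old class $j$ with probability $1-\rho$.
- A vertex of $R$ goes to old class $j$ with probability $\kappa_j$.

Let $\pi_x$ be the resulting probability vector at $x$, and put $f(x,y):=\pi_x\cdot\pi_y-\mathbf 1_{\mathcal W}(x,y)$. Since $w(x,x)=0$, the complete multipartite graph with these classes has expected cost $\langle w\mathbf 1_{\mathcal W}\rangle+\langle wf\rangle$.

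The average of the vectors $\pi_x$ has entries $\kappa_j$ on the old classes and $\rho/m$ on the new ones. Hence $\langle f\rangle=r^2/m$. Also,
$$-2\rho\le f(x,y)\le\frac{\rho^2}m+\frac{1+5\eta}q\big(\mathbf 1_R(x)+\mathbf 1_R(y)\big).$$
Write $w=1+(w-1)_+-(1-w)_+$. By (4.1) and (4.4),
$$\langle wf\rangle\le r^2/m+4\eta r+2\eta r\le(0.975+10\eta)r+r_3/3 .$$
Since $r>0$ and $0.975+10\eta<1-4\eta$, the expected cost is less than (4.5). As $t+m\le q$, this contradicts the optimality of $G$. ∎

## 5. Proof of the stability theorem

In this section, the constants in $O(\cdot)$ are absolute. Choose absolute constants with $1/C\ll1/q_0\ll1/s_0\ll\eta$. Every large pair lies in one of two ranges:
$$\text{(I)}\ \ s\ge s_0;\qquad\qquad\text{(II)}\ \ 4\le s<s_0\ \text{ and }\ q\ge q_0 .$$

### 5.1. Analytic estimates

Let $b:=\lfloor ps\rfloor$ and $a:=\log(1+1/b)$. Then $\max\{3,s/3\}\le b\le s-1$ and $1/s\le a\le3/s$. In range (II) we have $b=s-1$. Define
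$$L(j):=\log b+a(j-b),\qquad g(j):=L(j)-\log j,\qquad \Pi(j):=\frac{(j-b)(j-b-1)}{s^2}.$$
Thus $g$ is the gap between the logarithm and its chord through $b$ and $b+1$. Note that $\Pi\ge0$ on the integers.

**Lemma 5.1.** *The following hold for all integers $0\le j\le s$.*

*(i) $\Pi(j)/12\le g(j)\le s^2\Pi(j)$.*

*(ii) $g(j)\ge\log b-1-\log j$.*

*(iii) $(j-ps)^2\le24s^2g(j)+(s-j)+s/q$.*

*(iv) If $X$ is a sum of $s$ independent indicators and $\lambda:=s-\mathbb EX\le0.6s$, then*
$$\mathbb Eg(X)=O(s^{-2})\big(\lambda+(\mathbb EX-ps)^2\big).$$

The proof is in the Appendix.

### 5.2. Contributions

An *attachment* to a template $\phi$ on $V$ is a tuple $A=(A_1,\dots,A_s)$ of subsets of $V$ such that $A_c$ spans no $K_q$ in $\phi^{-1}(c)$. Put $d_A(y):=|\{c:y\in A_c\}|$ and
$$U(A):=\mathbb E_y\log d_A(y),\qquad D(A):=\mathbb E_yd_A(y),\qquad \Psi(A):=\mathbb E_yg(d_A(y)).$$
We call $U(A)$ the *contribution* of $A$. It satisfies $U=L(D)-\Psi$. The $s$ neighbourhoods of a vertex $x$ form an attachment, which we also denote by $x$.

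Call $\phi$ *$\theta$-stable* if every template $\phi'$ on $V$ satisfies
$$\operatorname{val}(\phi')\le\operatorname{val}(\phi)+\theta\operatorname{dist}(\phi,\phi').$$
For the rest of this subsection, $\phi$ is $\theta$-stable and $|V|=N$, where $\theta,1/N\ll1/k,1/s$. Terms $o(1)$ tend to zero uniformly as $\theta,1/N\to0$.

Replacing the neighbourhoods of $x$ by the sets $A_c\setminus\{x\}$ gives a template at distance at most $2/N$ from $\phi$. So $U(A)\le U(x)+\theta+(\log s)/N$. Consequently, for all vertices $x$ and attachments $A$,
$$U(x)=\operatorname{val}(\phi)+o(1),\qquad U(A)\le\operatorname{val}(\phi)+o(1). \tag{5.1}$$

Let $M(x):=s-D(x)$ be the average number of colours missing from a pair at $x$.

**Lemma 5.2.** *Every vertex $x$ satisfies $M(x)\le s/q+O(1/q)$. Moreover, $\Psi(x)=O(1/(sq))$ in range (I), and $\Psi(x)=O(s^4/q^2)$ in range (II).*

*Proof.* Let $X_0\sim\operatorname{Bin}(s,p)$. Compare $\phi$ with the template given by a uniformly random labelling $V\to[q]^s$. By stability and Lemma 5.1(iv),
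$$\operatorname{val}(\phi)\ge\mathbb E\log X_0-o(1)\ge L(ps)-O(1/(sq)).$$
Since $L(D(x))\ge U(x)$ and $a\ge1/s$, (5.1) gives the bound on $M(x)$.

Turán's theorem gives $\mathbb E_yM(y)\ge s/q$. Hence $\mathbb E_y|M(y)-s/q|=O(1/q)$, and so
$$\mathbb E_y(M(y)-s/q)^2=O(s/q). \tag{5.2}$$

Fix $x$ and $0<\kappa\le1/20$. We form a random attachment $A$, treating the colours independently. With probability $\kappa$, let $A_c$ be the colour-$c$ neighbourhood of $x$. Otherwise, let it be the colour-$c$ neighbourhood of a uniformly random vertex. As $L$ is affine, (5.1) gives
$$\mathbb EL(D(A))=\kappa L(D(x))+(1-\kappa)\mathbb E_yL(D(y))\ge\operatorname{val}(\phi)+\kappa\Psi(x)-o(1).$$
On the other hand, $\mathbb EU(A)\le\operatorname{val}(\phi)+o(1)$. Therefore
$$\kappa\Psi(x)\le\mathbb E_y\mathbb Eg(X_y)+o(1),\qquad\text{where }X_y:=d_A(y). \tag{5.3}$$
For fixed $y$, the variable $X_y$ is a sum of $s$ independent indicators, and
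$$\lambda_y:=s-\mathbb EX_y=\kappa(s-\phi_{xy})+(1-\kappa)M(y).$$

*Range (I).* Here $\lambda_y\le0.6s$ and $\mathbb E_y\lambda_y=O(s/q)$. Also,
$$(\mathbb EX_y-ps)^2\le2\kappa^2(\phi_{xy}-ps)^2+2(M(y)-s/q)^2 .$$
By Lemma 5.1(iii), (iv) and (5.2), inequality (5.3) becomes
$$\kappa\Psi(x)\le O(\kappa^2)\Psi(x)+O(1/(sq)).$$
Taking $\kappa$ to be a small absolute constant gives the claimed bound.

*Range (II).* Put $Y:=s-X_y$ and $m:=s-\phi_{xy}$. As $b=s-1$, Lemma 5.1(i) gives $g(X_y)\le Y(Y-1)$ and $m(m-1)\le12s^2g(\phi_{xy})$. Summing over ordered pairs of distinct colours gives
$$\mathbb EY(Y-1)\le\kappa^2m(m-1)+2\kappa mM(y)+M(y)^2 .$$
Since $\mathbb E_ym=M(x)$, inequality (5.3) becomes
$$\kappa\Psi(x)\le12s^2\kappa^2\Psi(x)+O(s^2/q^2).$$
Take $\kappa=1/(24s^2)$. ∎

For a colour $c$, the gain from having $c$ on the pair $xy$ is
$$w_c(x,y):=\log(j+1)-\log j,\qquad\text{where }j=|\phi(xy)\setminus\{c\}|.$$
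By our convention, this is zero when $j=0$, and in particular when $x=y$.

**Lemma 5.3.** *There is $a'=a'(k,s)>0$ such that, for every colour $c$, the function $w_c/a'$ satisfies (4.1) with $\eta/2$ in place of $\eta$. Also, $\mathbb P_y(\phi_{xy}\le1)\le\eta/q$ for every $x$.*

*Proof.* Fix $x$. By Lemma 5.1(ii), we have $g(0),g(1)\ge\log3-1>1/12$. So $\mathbb P_y(\phi_{xy}\le1)\le12\Psi(x)$, which is at most $\eta/(2q)$ in both ranges.

*Range (II).* Take $a':=a=\log\frac s{s-1}$. Then $w_c(x,y)\ge a'$ whenever $\phi_{xy}\ge2$, which gives the second condition in (4.1). Moreover, $w_c/a'\le s$ everywhere, and $w_c(x,y)=a'$ whenever $\phi_{xy}=s$. So
$$\mathbb E_y(w_c/a'-1)_+\le sM(x)=O(s^2/q)\le\eta/2.$$

*Range (I).* Take $a':=(1-\eta/4)a$. Call $y$ *typical* if $|\phi_{xy}-b|\le s^{3/4}$. For such $y$ we have $w_c(x,y)=(1+O(s^{-1/4}))a$, and hence $1\le w_c/a'\le1+\eta/3$. By Lemmas 5.1(i) and 5.2, the proportion of atypical $y$ is $O(s^{-1/2}/q)$. This gives the second condition.

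For the first condition, we split the atypical $y$ into two groups.

- Those with $\phi_{xy}\ge s^{3/4}$ have $w_c/a'=O(s^{1/4})$. They contribute $O(s^{-1/4})$.
- The others have $g(\phi_{xy})\ge\frac14\log s-O(1)$ by Lemma 5.1(ii), so their proportion is $O(1/(s\log s))$. As $w_c/a'=O(s)$, they contribute $O(1/\log s)$.

Both contributions are less than $\eta/12$, by the choice of $s_0$. ∎

### 5.3. Proof of Theorem 3.1

Given $\phi$, choose a template $\psi$ on $V$ maximising $\operatorname{val}(\psi)-\theta\operatorname{dist}(\phi,\psi)$. Then (S1) holds, and $\psi$ is $\theta$-stable by the triangle inequality.

Fix a colour $c$. Let $G:=\psi^{-1}(c)$, and let $w_c$ be defined from $\psi$. Put
$$w:=\begin{cases}(w_c+\theta)/a'&\text{on the edges of }G,\\ (w_c-\theta)_+/a'&\text{elsewhere.}\end{cases}$$
By Lemma 5.3, $w$ satisfies (4.1), provided that $\theta\le\eta a'/(2q)$.

We claim that $G$ has maximum $w$-weight among $K_k$-free graphs. Let $G'$ be a competitor. We may assume that $w_c>\theta$ on $G'\setminus G$, since the other new edges have weight zero and can be deleted. Let $\psi'$ be obtained from $\psi$ by using $G'$ for colour $c$. Then
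$$a'\,\mathbb E_{x,y}\,w\,(\mathbf 1_{G'}-\mathbf 1_G)=\operatorname{val}(\psi')-\operatorname{val}(\psi)-\theta\operatorname{dist}(\psi,\psi')\le0,$$
as claimed.

By Theorem 4.1, $G$ has a proper colouring $z_c:V\to[q]$. Deleting any class leaves a $K_q$-free graph, so (S3) holds. Doing this for every $c$ defines $z$, with $\psi(xy)\subseteq\Delta(z(x),z(y))$ for all $x,y$. Property (S4) now follows from Lemma 5.3.

Finally, suppose that the inclusion is strict on a pair with $d(z(x),z(y))\ge2$. Adding the missing colours to this pair gives a template, and raises $\log\psi_{xy}$ by at least $\log\frac s{s-1}>\theta$. This contradicts stability, so (S2) holds. ∎

## 6. Proof of the exact result

Fix a large pair $(k,s)$. In this section, the constants in $O(\cdot)$ may depend on $k$ and $s$. Put $\ell:=2q+1$.

### 6.1. Tools

Let $\chi$ be a valid colouring of an $n$-vertex graph, where $n\ge\ell$. Write $x\sim_cy$ if $x=y$, or if the common colour-$c$ neighbourhood of $x$ and $y$ contains a $K_{q-1}$ in colour $c$. We call such a clique a *witness*.

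A set $S$ of vertices is *coded* if there is a map $z:S\to[q]^s$ such that $z_c(x)=z_c(y)$ implies $x\sim_cy$. The colouring $\chi$ is *rigid* if every set of $\ell$ vertices is coded.

**Lemma 6.1.** *If $\chi$ is valid and rigid, then each colour class, viewed as a spanning subgraph, has exactly $q!$ proper $q$-colourings.*

*Proof.* Fix $c$. Related vertices are not joined in colour $c$, since $\chi$ is valid. So on a coded set, $z_c$ properly colours $\chi^{-1}(c)$. Moreover, a proper $q$-colouring of two related vertices together with their witness gives these two vertices the same colour.

If $x\sim_cy\sim_cx'$, then these vertices and their witnesses lie in a set of $\ell$ vertices. This set is coded, so $z_c(x)=z_c(y)=z_c(x')$, and hence $x\sim_cx'$.

Thus $\sim_c$ is an equivalence relation with independent classes. Among any $q+1$ vertices two are related, so there are at most $q$ classes. A witness together with one of its two related vertices forms a $K_q$, so there are exactly $q$ classes. Every proper $q$-colouring is constant on the classes and uses all $q$ colours. ∎

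The next lemma uses the Cauchy–Schwarz step from the symmetrisation argument of [17].

**Lemma 6.2.** *Each $H\in\{F,Z\}$ satisfies $H(n)=e^{Qn^2/2+o(n^2)}$ and $H(n-\ell)\le e^{-(\ell Q-o(1))n}H(n)$.*

*Proof.* The first statement for $Z$ follows from $Z(n)\le q^{sn}F(n)$, Construction 1.1 and Theorem 2.2.

Let $G$ attain $H(n)$, and let $G^+$ be obtained by adding a non-adjacent twin of a vertex $v$. For each object $\sigma$ counted by $H(G-v)$, let $e(\sigma)$ be its number of extensions to $G$. Then $H(G)=\sum e(\sigma)$ and $H(G^+)=\sum e(\sigma)^2$. Therefore $H(n)^2\le H(n-1)H(n+1)$, and so $\log H$ is convex.

For fixed $\varepsilon>0$ and $m=\lceil\varepsilon n\rceil$, convexity gives
$$\frac{\log H(n)-\log H(n-\ell)}\ell\ge\frac{\log H(n)-\log H(n-m)}m=\big(Q(1-\varepsilon/2)-o(1)\big)n .$$
Now let $\varepsilon\to0$. ∎

We use the multicolour regularity lemma and the embedding lemma [14]. We need the latter in the following form. Let $\varepsilon\ll\xi,1/k$, and suppose that at most $k$ large clusters are pairwise $\varepsilon$-regular with density at least $\xi$. Then any subsets of these clusters of relative size at least $\xi$ contain a transversal clique.

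### 6.2. Almost all small sets are coded

**Lemma 6.3.** *There is $\gamma>0$ such that the following holds for large $n$. Let $G$ have $n$ vertices, and let $S\subseteq V(G)$ with $|S|=\ell$. Then all but at most $e^{(Q/2-\gamma)n^2}$ valid colourings of $G-S$ have at most $e^{(\ell Q-\gamma)n}$ valid extensions to $G$ in which $S$ is not coded.*

*Proof.* Choose constants
$$1/n\ll\gamma\ll\varepsilon\ll\xi\ll\zeta\ll\delta\ll1/k,1/s.$$

**Step 1: the template.** For each valid colouring of $G-S$, fix an equitable partition $V_1,\dots,V_N$ in which all but $\varepsilon N^2$ pairs are $\varepsilon$-regular in every colour. Here $N\ge1/\varepsilon$, and $N$ is bounded in terms of $\varepsilon$ and $s$.

If $ij$ is a regular pair, let $\phi(ij)$ be the set of colours that have density at least $\xi$ on it. Otherwise, let $\phi(ij):=\emptyset$. By the embedding lemma, $\phi$ is a template on $[N]$.

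Only $O(\xi n^2)$ edges have a colour not allowed by $\phi$. By specifying these edges and their colours first, we see that at most $\exp((\operatorname{val}(\phi)/2+\zeta/8)n^2)$ colourings have a given partition and template. There are $e^{o(n^2)}$ partitions and templates. So at most $e^{(Q/2-\gamma)n^2}$ colourings have $\operatorname{val}(\phi)<Q-\zeta$. Fix any other colouring, together with its partition and template.

Suppose that we add to $\phi$ exactly $tN$ new vertices for each of the attachments $A^1,\dots,A^m$, with no colours between new vertices. The result is a template of value
$$\frac{\operatorname{val}(\phi)+2t\sum_iU(A^i)}{(1+mt)^2}. \tag{6.1}$$
This is at most $Q$. Taking $m=1$ and $tN=\lceil\sqrt\zeta N\rceil$ shows that every attachment satisfies
$$U(A)\le Q+O(\sqrt\zeta). \tag{6.2}$$

**Step 2: typical extensions.** Consider a valid extension to $G$. For $x\in S$ and $i\in[N]$, let $T_x(i)$ be the set of colours in which $x$ has at least $\xi|V_i|$ neighbours in $V_i$. By the embedding lemma, the sets $A^x_c:=\{i:c\in T_x(i)\}$ form an attachment $A^x$.

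Let $x,y\in S$ be distinct and let $c\in[s]$. Call $i$ *poor* for $(x,y,c)$ if both of the following hold:

- $T_x(i)$ and $T_y(i)$ both contain $c$ and have at least two elements;
- $x$ and $y$ have fewer than $|V_i|/(2s^2)$ common colour-$c$ neighbours in $V_i$.

We claim that all but $e^{(\ell Q-\gamma)n}$ extensions have the following two properties.

(a) $U(A^x)\ge Q-\delta$ for every $x\in S$.

(b) For each $(x,y,c)$, at most $\delta N$ clusters are poor.

The number of choices for the lists $T_x(i)$ is bounded independently of $n$, so fix them. There are at most $e^{\zeta n}$ ways to specify the colours inside $S$, the $O(\xi n)$ edges leaving $S$ whose colour is not in the relevant list, and the colours of those edges.

The rest of the extension is determined by an array. This array has one entry from $T_x(i)$ for each $x\in S$ and $u\in V_i$ with $T_x(i)\ne\emptyset$. If $xu$ is a non-edge or has already been coloured, we use a fixed default entry. There are at most $\exp(n\sum_xU(A^x)+\zeta n)$ arrays. By (6.2), at most $e^{(\ell Q-\delta/2)n}$ extensions violate (a).

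To count the extensions violating (b), also fix $(x,y,c)$ and a set of more than $\delta N$ poor clusters. Choose the default entries to be different from $c$ whenever possible. In a uniformly random array, each vertex $u$ of these clusters has the entry $c$ for both $x$ and $y$ with probability at least $s^{-2}$, independently. By Chernoff's bound, a proportion at most $e^{-\delta n/(10s^2)}$ of the arrays can make all of these clusters poor. Since $\zeta\ll\delta$, the claim follows from (6.2).

**Step 3: the labels.** We show that (a) and (b) imply that $S$ is coded. Add $\lceil\delta N\rceil$ new vertices to $\phi$ for each attachment $A^x$, and call the resulting template $\phi^+$. Let $N^+$ be its number of vertices. By (6.1) and (a),
$$\operatorname{val}(\phi^+)\ge Q-O(\delta^2).$$

Apply Theorem 3.1 to $\phi^+$ to obtain $\psi$ and $z$. Call a pair *faulty* if $\phi^+$ and $\psi$ differ on it. By (S1), there are $O(\delta^2N^2)$ faulty pairs. So each $x\in S$ has a copy $x^*$ that lies in only $O(\delta N)$ faulty pairs. Put $z(x):=z(x^*)$.

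Suppose that $x\neq y$ and $z_c(x)=z_c(y)$. Without loss of generality, this common symbol is $q$. For $j\in[q-1]$, let $C_j$ be the set of vertices $i$ of $\phi^+$ such that $z_c(i)=j$ and $z(i)$ is at distance at least two from both $z(x)$ and $z(y)$. By (S3) and (S4), we have $|C_j|\ge(1-4\eta)N^+/q$.

Choose $i_j\in C_j$ independently and uniformly. For $j\ne j'$, let $p_{jj'}$ be the probability that $d(z(i_j),z(i_{j'}))\le1$. By (S4), we have $\sum_{j'}p_{jj'}\le2\eta$ for each $j$. Each of these events is independent of the family of events with disjoint index pairs. So the general Lovász Local Lemma [3, Lemma 5.1.1] applies with weights $2p_{jj'}$. It shows that none of the events occurs with probability at least
$$\prod_{j<j'}(1-2p_{jj'})\ge2^{-q}.$$

The probability that some $i_j$ is new or poor for $(x,y,c)$, or that some pair $i_ji_{j'}$, $x^*i_j$ or $y^*i_j$ is faulty, is $O(\delta)<2^{-q}$. Fix a choice that avoids all of these events.

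By (S2), the clusters $i_1,\dots,i_{q-1}$ form a clique in $\phi^{-1}(c)$. Also by (S2), every list $T_x(i_j)$ and $T_y(i_j)$ contains $c$ and has at least two elements. As $i_j$ is not poor, the common colour-$c$ neighbourhood of $x$ and $y$ has relative size at least $1/(2s^2)$ in $V_{i_j}$. The embedding lemma now gives a witness, so $x\sim_cy$. ∎

### 6.3. Proof of Theorem 2.1

Let $\gamma$ be given by Lemma 6.3. Summing over $S$ and using Lemma 6.2, the number of valid colourings of $G$ that are not rigid is at most
$$n^\ell\Big(s^{\ell n}e^{(Q/2-\gamma)n^2}+F(n-\ell)e^{(\ell Q-\gamma)n}\Big)\le e^{-\gamma n/2}F(n).$$
Together with Lemma 6.1, this proves (i).

Similarly, the number of pairs $(z,\chi)$ counted by $Z(G)$ in which $\chi$ is not rigid is at most
$$n^\ell\Big(q^{sn}s^{\ell n}e^{(Q/2-\gamma)n^2}+q^{s\ell}Z(n-\ell)e^{(\ell Q-\gamma)n}\Big)\le e^{-\gamma n/2}Z(n).$$
By Lemma 6.1, each rigid valid colouring occurs in exactly $(q!)^s$ pairs. Let $R(G)$ be the number of rigid valid colourings. Then
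$$0\le F(G)-R(G)\le e^{-\gamma n/2}F(n),\qquad 0\le Z(G)-(q!)^sR(G)\le e^{-\gamma n/2}Z(n).$$
Applying the second bound to a graph attaining $Z(n)$ gives $Z(n)\le2(q!)^sF(n)$. Part (ii) follows, after decreasing $\gamma$. ∎

## 7. Estimating the energy

We expand $\mathcal E$ in binomial moments of the distance distribution, as Ashikhmin and Barg [5] and Cohn and Zhao [8] do for other energies. In this section, implied constants depend only on $\varepsilon$. We may assume that $\varepsilon<1/20$ and $s\ge C$, so Theorems 2.1 and 2.2 apply.

### 7.1. An expansion

For $1\le j<s$, put
$$c_j:=\int_0^\infty(1-e^{-x})^je^{-(s-j)x}\,\frac{dx}x>0,$$
and let $c_s:=\log s-\sum_{1\le j<s}\binom sjc_j$. Then
$$\log(s-m)=\log s-\sum_{j\ge1}\binom mjc_j\qquad\text{for }0\le m\le s.$$
For $m<s$, this follows from $\log\frac s{s-m}=\int_0^\infty(e^{-(s-m)x}-e^{-sx})\,dx/x$ and the binomial theorem. For $m=s$, it is the definition of $c_s$.

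For non-empty $J\subseteq[s]$, let $P_J$ be the probability that two independent words with law $\mu$ agree on $J$. Then $P_J\ge q^{-|J|}$, and
$$\mathcal E(\mu)-Q_{\rm bin}=-\sum_{J\ne\emptyset}c_{|J|}\big(P_J-q^{-|J|}\big). \tag{7.1}$$

**Lemma 7.1.** *Let $T_t:=\sum_{j>t}\binom sjc_j$. If $s\to\infty$ and $t/s\to\beta\in(0,1)$, then*
$$T_t\to-\gamma_{\rm E}-\log\log\frac1{1-\beta}.$$
*This limit is positive for $\beta<\tau$ and negative for $\beta>\tau$. For large $s$ we also have $c_s<0$, $\ \sum_j\binom sj|c_j|=O(\log s)$ and $c_{s-1}\ge1/(s(s+1))$.*

*Proof.* Let $X_1<\dots<X_s$ be the order statistics of $s$ independent exponential variables of mean one. For $j<s$,
$$\binom sjc_j=\int_0^\infty\mathbb P(X_j\le x<X_{j+1})\,\frac{dx}x=\mathbb E\log\frac{X_{j+1}}{X_j}.$$
Since $\mathbb E\log X_1=-\gamma_{\rm E}-\log s$, it follows that $T_t=-\gamma_{\rm E}-\mathbb E\log X_{t+1}$ for $t<s$.

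The variable $X_{t+1}$ is a sum of independent exponentials with means $1/s,\dots,1/(s-t)$. So it tends to $\log\frac1{1-\beta}$ in probability. Both it and its reciprocal have bounded means, so its logarithm is uniformly integrable. This gives the limit.

Next, $c_s=T_{s-1}\le T_{\lfloor s/2\rfloor}<0$ for large $s$, and $-c_s\le\gamma_{\rm E}+\log\mathbb EX_s=O(\log\log s)$. This gives the bound on the sum. The bound on $c_{s-1}$ follows from $1/x\ge e^{-x}$. ∎

### 7.2. Proof of Theorem 2.3

**The upper bound.** Take $t:=\lfloor(\tau-\varepsilon/2)s\rfloor$, so that $T_t=\Omega(1)$. Let $d$ denote the distance between two independent words with law $\mu$. In (7.1), discard the terms with $|J|\le t$. For the other terms, use
$$P_J\ge P_{[s]}=\mathbb P(d=0),\qquad\sum_{|J|=s-1}(P_J-P_{[s]})=\mathbb P(d=1).$$
This gives
$$\mathcal E(\mu)-Q_{\rm bin}\le O(q^{-t}\log s)-T_t\,\mathbb P(d=0)-c_{s-1}\mathbb P(d=1). \tag{7.2}$$
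The upper bound on $Q$ now follows from Theorem 2.2.

**Extremal graphs.** Let $G$ be extremal. By Theorem 2.1, we have $Z(G)\ge F(n)$ for large $n$. So some labelling $z$ gives distinct labels to adjacent vertices and satisfies
$$\sum_{xy\in E(G)}\log d(z(x),z(y))\ge(Q-o(1))n^2/2.$$
In particular, $G$ is $q^s$-colourable.

The distribution $\mu$ of the labels satisfies $Q-o(1)\le\mathcal E(\mu)\le Q$. Hence $G$ contains all but $o(n^2)$ of the pairs whose labels are at distance at least two. By (7.2), the non-edges of $G$ have density $O(s^2q^{-t}\log s)+o(1)$. Turán's theorem gives the bound on the clique number.

**The lower bound.** Now take $t:=\lceil(\tau+\varepsilon/2)s\rceil$, so that $-T_t=\Omega(1)$. Identify $[q]$ with $\mathbb Z_q$. Let $\mathcal D$ be the set of non-trivial characters of $\mathbb Z_q^s$ that depend on at most $t$ coordinates. Put $D:=|\mathcal D|$ and $r:=\lceil8Ds\log q\rceil$.

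We have $D\le2^sq^t$. Since $t\le0.46s$ and $2\sqrt{q-1}\le q$, we also have
$$D\le e^{-\Omega(s)}\big(2\sqrt{q-1}\big)^s\le2e^{-\Omega(s)}q^{s-1/2}.$$
Hence $r\le e^{-\Omega(s)}q^s$.

Choose independent uniform words $u_1,\dots,u_r$, and let $\nu$ be their empirical distribution. Put
$$f(u):=\frac1r\sum_{i=1}^r\sum_{\xi\in\mathcal D}\xi(u-u_i),\qquad \mu(u):=\frac{\nu(u)}2+\frac{1-f(u)}{2q^s}.$$
For fixed $u$, the inner sums are independent real variables with mean zero, variance $D$ and absolute value at most $D$. Bernstein's inequality gives
$$\mathbb P(f(u)>1)\le e^{-3r/(8D)}\le q^{-3s}.$$
So with probability at least $1-q^{-2s}$ we have $f\le1$ everywhere. In that case $\mu$ is a probability distribution with $\mu\ge\nu/2$, and hence $P_{[s]}\ge1/(4r)$.

Write $\hat\mu(\xi):=\sum_u\mu(u)\overline{\xi(u)}$. This vanishes on $\mathcal D$. At every other non-trivial character it equals $\hat\nu(\xi)/2$, and $\mathbb E|\hat\nu(\xi)|^2=1/r$. By Parseval's identity,
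$$P_J-q^{-|J|}=q^{-|J|}\sum_\xi|\hat\mu(\xi)|^2,$$
where the sum is over the non-trivial characters that depend only on $J$. The right-hand side is non-negative for every outcome. It vanishes when $|J|\le t$, and otherwise has mean at most $1/(4r)$.

Therefore some outcome has $f\le1$ and
$$\sum_{0<|J|<s}c_{|J|}\big(P_J-q^{-|J|}\big)\le\frac{T_t-c_s}{4r(1-q^{-2s})}.$$
For this outcome, (7.1) and Lemma 7.1 give
$$\mathcal E(\mu)-Q_{\rm bin}\ge|c_s|\Big(\frac1{4r}-q^{-s}\Big)-\frac{T_t-c_s}{4r(1-q^{-2s})}\ge\frac{-T_t-e^{-\Omega(s)}}{4r}=\Omega(1/r).$$
Since $r\le9s2^sq^t\log q$, this is at least $2^{-s}q^{-(\tau+\varepsilon)s}$ for large $s$. ∎

## 8. Concluding remarks

### 8.1. The remaining pairs

The constant $C$ could be extracted from the proof, but it would be very large, because Lemma 5.3 saves only a factor of $\log s$ in range (I). We do not expect any pair to be a true exception.

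**Conjecture 8.1.** *The identity $Q(k,s)=\max_\mu\mathcal E(\mu)$ holds for all $k\ge3$ and $s\ge2$.*

By [1] and Theorem 2.2, only finitely many cases of this conjecture remain open.

### 8.2. The energy problem

For large pairs, determining $Q$ is now a question purely about codes. For fixed $k$, Theorem 2.3 shows that $Q-Q_{\rm bin}=e^{-\Theta(s)}$, but the exponents in its two bounds differ.

**Problem 8.2.** *For fixed $k$, does $\frac1s\log\big(Q(k,s)-Q_{\rm bin}\big)$ converge as $s\to\infty$? If so, what is its limit?*

## Appendix

*Proof of Lemma 5.1.* For $j\ge1$, the error formula for linear interpolation gives
$$g(j)=\frac{s^2\Pi(j)}{2\xi^2}\qquad\text{for some real }\xi\text{ with }\min\{j,b\}\le\xi\le s. \tag{A.1}$$
This proves (i) for $j\ge1$. For $j=0$, we have $1/12<\log3-1\le g(0)\le\log b$ and $s^2\Pi(0)=b(b+1)\le s^2$, so (i) holds in this case too. Part (ii) follows from $ab\le1$.

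Since $b\le ps<b+1$, every integer $j\notin\{b,b+1\}$ satisfies
$$\tfrac12(j-ps)^2\le s^2\Pi(j)\le2(j-ps)^2. \tag{A.2}$$
If $j\in\{b,b+1\}$, then $\Pi(j)=0$ and $(j-ps)^2\le|j-ps|\le(s-j)+s/q$. Together with (i), these bounds prove (iii).

For (iv), (A.1) and (A.2) give $g(j)\le100(j-ps)^2/s^2$ whenever $j\ge s/10$. Also, $g(j)\le L(s)\le\log s+2$ for all $j$. As $\operatorname{Var}X\le\lambda$, we obtain
$$\mathbb Eg(X)\le100s^{-2}\big(\lambda+(\mathbb EX-ps)^2\big)+(\log s+2)\,\mathbb P(X<s/10).$$
Let $m:=\lceil0.9s\rceil$. A union bound and Maclaurin's inequality give
$$\mathbb P(s-X\ge m)\le\binom sm\Big(\frac\lambda s\Big)^m\le e^{0.33s}\,0.6^{m-1}\,\frac\lambda s=O\big(\lambda e^{-s/10}\big).$$
This proves (iv). ∎
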